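\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,tikz-cd}
\usepackage[a4paper,margin=1.05in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{theonn}{Theorem}
\theoremstyle{definition}
\newtheorem{exe}[theo]{Example}
\numberwithin{equation}{section}
\newcommand{\Rb}{\mathbb R}\newcommand{\Cb}{\mathbb C}\newcommand{\Zb}{\mathbb Z}
\newcommand{\Qb}{\mathbb Q}\newcommand{\Fb}{\mathbb F}\newcommand{\Ab}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\Vsc}{\mathscr V}\newcommand{\Tsc}{\mathscr T}
\newcommand{\Hr}{\mathrm H}\newcommand{\CH}{\mathrm{CH}}\newcommand{\SH}{\mathrm{SH}}
\newcommand{\BGL}{\mathrm{BGL}}\newcommand{\BSL}{\mathrm{BSL}}
\newcommand{\BSO}{\mathrm{BSO}}\newcommand{\BSU}{\mathrm{BSU}}
\renewcommand{\Re}{\operatorname{Re}}\DeclareMathOperator{\Be}{Be}
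\DeclareMathOperator{\Map}{Map}\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\tp}{\mathrm t}

\title{On the gluing of vector bundles on smooth real affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, in every rank and dimension, what the real locus contributes to the classification of vector bundles on a smooth real affine variety $X$. Let $U_n$ be the quadric $x_1^2+\dots+x_n^2=-1$. We prove that, as $n$ grows, a vector bundle on $X$ amounts to an algebraic bundle on $X\times U_n$ glued to a topological bundle on $X(\Rb)$. No prime is inverted. In odd rank the topological datum is redundant: projective modules that become isomorphic when $-1$ is made a generic sum of sufficiently many squares are already isomorphic. Away from $2$, the complexification of $X$ can replace $X\times U_n$. Rationally, this gives a classification by Chern classes, an Euler class and one secondary class.
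\end{abstract}

\section{Introduction}

\paragraph*{Algebra and topology over the real numbers.} Let $X$ be a smooth real affine variety and let $\Vsc_r(X)$ be the set of isomorphism classes of its vector bundles of rank $r$. A bundle $E$ has a complexification $E_\Cb$, a topological bundle $E(\Rb)$ on $X(\Rb)$, and Chern classes, which define a map $\varphi_r(X):\Vsc_r(X)\to\prod_{i=1}^r\CH^i(X)$. One expects the real theory to be the complex theory corrected by the topology of $X(\Rb)$. There are precise results of this kind for surfaces \cite{BO} and for splitting in top rank \cite{BDM}. When $X(\Rb)$ has little cohomology in high degrees, several complex theorems persist in corank at most one \cite{AFL,BFL} and on threefolds \cite{Ler}.

The naive form of this expectation is false. Asok, Fasel and Lerbet \cite{AFL} constructed a nontrivial rank $2$ bundle $E$ on a threefold such that $E(\Rb)$ and the Chern classes of $E$ are trivial; then $E_\Cb$ is trivial as well \cite{AF}. Lerbet \cite{Ler} showed that such a bundle need not even be stably trivial. This leaves two questions, which we consider with no restriction on the rank, the dimension or the real locus.
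\begin{itemize}
\item[(A)] Is the contribution of the real points to $\Vsc_r(X)$ purely topological?
\item[(B)] To what extent is the rest determined by $X_\Cb$?
\end{itemize}

To answer (A), we separate the real points from everything else by means of the quadrics
\[U_n=\operatorname{Spec}\Rb[x_1,\dots,x_n]/(1+x_1^2+\dots+x_n^2),\qquad \operatorname{Spec}\Cb=U_1\subset U_2\subset\cdots.\]
Their union is universal for smooth varieties without real points (Lemma \ref{lem:U}). The group $G=\operatorname{Gal}(\Cb/\Rb)$ acts on $U_n(\Cb)\simeq S^{n-1}$ antipodally. An algebraic bundle on $X\times U_n$ and a real topological bundle on $X(\Rb)$ each induce a \emph{Real bundle} on $X(\Rb)\times U_n(\Cb)$, that is, a complex bundle with an antilinear action of $G$.

\begin{theonn}[Theorem \ref{theo:main}]
Given $d$, $r$ and $n$, there is $n'\geqslant n$ such that the following holds for bundles of rank $r$ and for every smooth real affine variety $X$ of dimension at most $d$.
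\begin{itemize}
\item[(i)] Two bundles on $X$ are isomorphic if, and only if, there are isomorphisms between them over $X\times U_{n'}$ and over $X(\Rb)$ that induce homotopic isomorphisms of Real bundles.
\item[(ii)] If a bundle $\mathcal E$ on $X\times U_{n'}$ and a topological bundle $\xi$ on $X(\Rb)$ induce isomorphic Real bundles, there is a bundle $E$ on $X$ with $E_{|X\times U_n}\simeq\mathcal E_{|X\times U_n}$ and $E(\Rb)\simeq\xi$.
\end{itemize}
If $r$ is odd, both assertions hold with all reference to $X(\Rb)$ deleted.
\end{theonn}

Thus (A) has a positive answer. In odd rank, a projective module over a smooth real algebra $A$ is determined by its extension to $A[x_1,\dots,x_n]/(1+\sum x_i^2)$ for large $n$, and the image of $\varphi_r$ can also be read off there (Corollary \ref{cor:odd}). In every even rank the real locus is indispensable (Example \ref{exe:sharp}). Question (B) has a positive answer away from $2$.

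\begin{theonn}[Theorem \ref{theo:odd}]
Let $\Lambda\subseteq\Qb$ be a subring containing $1/2$ and let $Y$ be the $\Lambda$-localisation of the motivic space $\BSL_r$. For every smooth real variety $X$, the following square is homotopy cartesian:
\[\begin{tikzcd}
\Map(X,Y)\ar[r]\ar[d]&\Map(X_\Cb,Y)^{hG}\ar[d]\\
\Map(X(\Rb),\BSO(r)_\Lambda)\ar[r]&\Map(X(\Rb),\BSU(r)_\Lambda)^{hG}.
\end{tikzcd}\]
\end{theonn}

For $\Lambda=\Qb$ we deduce the image and the fibres of the rationalised Chern class map (Corollary \ref{cor:rational}); the computations of \cite{AFH} required $-1$ to be a sum of squares. At the prime $2$ our result is a descent theorem rather than an enumeration: we do not compute $\Vsc_r(X\times U_n)$, and we give no explicit value of $n'$.

The closest earlier results concern the localisation that retains only the real points. Bachmann \cite{Bac18} identified it with topology stably, and Asok, Bachmann, Elmanto and Hopkins \cite{ABEH} did so unstably. Our second theorem is an unstable form of Morel's splitting into plus and minus parts, and our first replaces this splitting by an integral gluing. The operation of killing anisotropic quadrics, complementary to ours, is studied in \cite{Vis,Tan}.

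The proof shows that the defect of gluing is killed by a power of $2$ and that it is $2$-divisible. The first step uses a vanishing line of the kind found in \cite{Lev13,BEO,BH}, with a d\'evissage by effectivity as in \cite{ABH}. The second uses Voevodsky's Margolis homology argument \cite{Voe03,OVV}, an Adams resolution (compare \cite{BEM}), and the form of the Sullivan conjecture due to Dwyer and Zabrodsky \cite{DZ}.

\paragraph*{Contents.} Section \ref{sec:prel} fixes notation and states the results that we import. Sections \ref{sec:bounded} and \ref{sec:mod2} carry out the two steps above for $S^1$-spectra. In Section \ref{sec:bundles} we pass to spaces and deduce the theorems on vector bundles.

\section{Preliminaries}\label{sec:prel}

\subsection{Motivic spectra}

A motivic space (resp.\ an $S^1$-spectrum) is an $\Ab^1$-invariant Nisnevich sheaf of spaces (resp.\ spectra) on smooth real varieties. We write $\pi_i$ for homotopy sheaves, and \emph{$s$-connective} means that $\pi_i=0$ for $i<s$. Motivic localisation preserves connectivity, and the homotopy sheaves of an $S^1$-spectrum inject into their generic stalks \cite{Mor}. The letter $K$ denotes a finitely generated extension of $\Rb$. We set $Y^V(X)=Y(X\times V)$ and $Y^\Cb=Y^{U_1}$.

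Let $\sigma:\SH^{S^1}(\Rb)\rightleftarrows\SH(\Rb):\omega$ be the stabilisation adjunction, and put $\pi_i(E)_n=\pi_i\omega(E\wedge\Gm^{\wedge n})$. On either side, the objects $V_+\wedge\Gm^{\wedge q}$ with $V$ smooth generate the localising subcategory of \emph{$q$-effective} objects. The corresponding covers and slices are $f_q$ and $s_q$. An object of $\SH(\Rb)$ is \emph{very effective} if it is built from the $V_+$ by colimits and extensions.

\begin{theo}[Levine, Bachmann--Yakerson, Bachmann]\label{theo:eff}
The functors $f_q$ preserve connectivity and commute with $\omega$. Let $A$ be a connective $q$-effective $S^1$-spectrum with $q\geqslant2$.
\begin{itemize}
\item[(a)] $A$ is built from the $V_+\wedge\Gm^{\wedge q}$ by colimits and extensions.
\item[(b)] For every $s$ there is a map $A\to A'$ with $s$-connective fibre, where $A'$ is a finite extension of spectra $\omega(E\wedge\Gm^{\wedge q})$ with $E$ very effective.
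\item[(c)] The map $\pi_0A\to\pi_0\omega\sigma A$ is surjective.
\end{itemize}
\end{theo}

The first sentence and (a) are in \cite[Theorems 7.1.1 and 9.0.3]{Lev08}, \cite[Proposition 4]{Bac17} and \cite[\S6]{BY}. The latter also shows that $\omega$ is $t$-exact on $q$-effective objects. In characteristic $0$ and for $q\geqslant2$, it is an equivalence on the hearts \cite[\S4.2]{Bac23}. This gives (c), and it gives (b) by Postnikov truncation.

Let $\rho:S^0\to\Gm$ be the point $-1$. The endomorphisms $u=1-\langle-1\rangle$ and $h=1+\langle-1\rangle$ of the sphere satisfy $u+h=2$ and $uh=0$, and $u$ is a multiple of $\rho$. Thus $E[1/2]=E^+\oplus E^-$, where $u=0$ on $E^+$ and $\rho$ is invertible on $E^-$. Since $h$ is the trace form of $p:\operatorname{Spec}\Cb\to\operatorname{Spec}\Rb$, the map $h:E\to E$ factors through $p_*p^*E$ \cite[Theorem 1.9]{Hoy}. Note that $\omega p_*p^*E=(\omega E)^\Cb$.

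\subsection{Realisations}

Let $\Re$ and $\Be$ be the colimit-preserving extensions of $V\mapsto V(\Rb)$ and $V\mapsto V(\Cb)$ to presheaves of spaces or spectra; $G$ acts on $\Be$. They invert motivic equivalences and preserve finite products, hence bar constructions. They therefore preserve connectivity and fibre sequences with connected base, and commute with $\Omega^\infty$ on connective spectra. The right adjoint of $\Re$ is given by $\tp S(X)=\Map(X(\Rb),S)$. For an $S^1$-spectrum $A$ we set
\[R(A)=\operatorname{fib}(A\to\tp\Re A).\]
We use two known facts.
\begin{itemize}
\item[(R1)] Real realisation identifies $\SH(\Rb)[\rho^{-1}]$ with spectra \cite{Bac18}, and $\tp$ is fully faithful \cite[Theorem 1.1]{ABEH}. Hence $R(\omega E)=0$ if $\rho$ is invertible on $E$. Also, $u$ is nilpotent on each compact object of $\SH(\Rb)$ with trivial real realisation.
\item[(R2)] The sheaf $\pi_l\tp S$ is the sheaf $\tp\pi_lS$ of locally constant functions $X(\Rb)\to\pi_lS$. In particular $R$ lowers connectivity by at most one.
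\end{itemize}
For (R2), cover $X(\Rb)$ by finitely many contractible open semialgebraic sets. On the real spectrum of a local ring, a finite clopen partition refines this cover \cite[\S19.2]{Sch}. So each point of $X$ has a neighbourhood $W$ such that $W(\Rb)\to X(\Rb)$ is null-homotopic on every component.

For a space or spectrum $B$ with $G$-action, put $B^{h_n}=\Map^G(U_n(\Cb),B)$. Our main object is the square
\begin{equation}\label{eq:square}
\begin{tikzcd}
Y\ar[r]\ar[d]&Y^{U_n}\ar[d]\\
\tp\Re Y\ar[r]&\tp\bigl((\Be Y)^{h_n}\bigr),
\end{tikzcd}
\end{equation}
where $Y$ is a pointed motivic space or an $S^1$-spectrum. The right arrow realises a map $X\times U_n\to Y$ and restricts it to $X(\Rb)\times U_n(\Cb)$. Let $P_n(Y)$ be the fibre product of the three corners other than $Y$, and set
\[\Phi_n(Y)=\operatorname{fib}(Y\to Y^{U_n}),\qquad\Psi_n(Y)=\operatorname{fib}(\Re Y\to(\Be Y)^{h_n}),\]
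\[D_n(Y)=\operatorname{fib}(Y\to P_n(Y))=\operatorname{fib}(\Phi_n(Y)\to\tp\Psi_n(Y)).\]

\begin{lem}\label{lem:weil}
For every $S^1$-spectrum $A$, there is a $G$-equivalence $\Re(A^\Cb)\simeq\Be A$. It identifies the map $\Re(A^\Cb)\to\Be(A^\Cb)^{h_n}$ with the diagonal $\Be A\to\Map(U_n(\Cb),\Be A)$.
\end{lem}

\begin{proof}
For a complex variety $X$, the diagonal $X\to X\times_\Rb\operatorname{Spec}\Cb$ induces $A^\Cb(X)\to A(X)$. This gives a map $\Be(A^\Cb)\to\Be A$ for any presheaf $A$. The composite $\Re(A^\Cb)\to\Be(A^\Cb)\to\Be A$ is a map between colimit-preserving functors of presheaves on smooth affine varieties. For $A=\Sigma^\infty V_+$ it identifies the real points of the Weil restriction of $V_\Cb$ with $V(\Cb)$, compatibly with $G$. So it is always an equivalence. If $A$ is a sheaf, then $A^\Cb(X)=A(X)\times A(X)$ for complex $X$, and conjugation exchanges the factors. Hence $\Be(A^\Cb)$ is coinduced from $\Be A$, which gives the second assertion.
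\end{proof}

The next proof is a Nash variant of the semi-topological construction of Friedlander and Walker.

\begin{lem}\label{lem:nash}
If an abelian sheaf $F$ vanishes on smooth varieties of dimension $j$, then $\pi_j\Re F=0$.
\end{lem}

\begin{proof}
Let $N_j$ be the ring of germs of Nash functions along the compact standard simplex in $\Delta^j(\Rb)$. By the Artin--Mazur theorem \cite[Theorem 8.4.4]{BCR}, it is a filtered union of smooth algebras of dimension $j$. So $F(N_j)=0$, and it suffices to prove that $\Re P\simeq|P(N_\bullet)|$ for all presheaves $P$. Both sides preserve colimits, so let $P$ be a smooth closed subvariety $V\subseteq\Ab^m$.

Take a continuous $j$-simplex $f$ of $V(\Rb)$ with Nash faces. The simplicial group $N_\bullet$ is a module over the contractible simplicial ring $\Rb[\Delta^\bullet]$, hence contractible. So the faces of $f$ extend to a Nash map $g$ into $\Rb^m$. Approximate $f-g$ uniformly by a polynomial multiple of the product of the barycentric coordinates, add $g$, and apply a Nash tubular retraction onto $V(\Rb)$ \cite[\S8.9]{BCR}. We get a Nash simplex homotopic to $f$ relative to its boundary. It follows that $V(N_\bullet)$ is a Kan complex equivalent to the singular complex of $V(\Rb)$.
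\end{proof}

\subsection{Towers and quadrics}

A tower $(F_n)$ of pointed sheaves is \emph{null} if, for all $d$ and $n$, some transition map $F_{n'}\to F_n$ is trivial on all smooth varieties of dimension $\leqslant d$. A tower of abelian sheaves is \emph{negligible} if the same holds for $2^a$ times a transition map, where $a$ may depend on $d$ and $n$. Both conditions define Serre subcategories of the towers of abelian sheaves. A \emph{pro-isomorphism} is a map with null kernel and cokernel. A tower of spaces or spectra is null, or negligible, if all its towers of homotopy sheaves are. For $S^1$-spectra this can be tested on the fields $K$ with $\trdeg K\leqslant d$. Two remarks follow from the definitions.
\begin{itemize}
\item[(T1)] A negligible tower on which $2$ is a pro-isomorphism is null.
\item[(T2)] Suppose that, for all $d$ and $n$, the tower $F$ has a map to a null (resp.\ negligible) tower that is injective at level $n$ in dimension $\leqslant d$. Then $F$ is null (resp.\ negligible).
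\end{itemize}
For fixed $n$, the functors $\Phi_n$ and $D_n$ lower connectivity by a bounded amount. So (T2) reduces statements about $\Phi_n(A)$ or $D_n(A)$ to targets of maps $A\to A'$ with arbitrarily connective fibres.

\begin{lem}\label{lem:U}
Over a base that maps to $U_m$, the inclusion $U_n\to U_{n+m+1}$ is $\Ab^1$-homotopic to a constant map. The motivic space $U_\infty=\operatorname{colim}U_n$ has no section over $X$ if $X(\Rb)\neq\emptyset$, and a contractible space of sections otherwise.
\end{lem}

\begin{proof}
Over such a base, the sum of $m+1$ squares splits off a hyperbolic plane. So the inclusion factors through the quadric $\sum_{i\leqslant n}x_i^2+yz=-1$ as $x\mapsto(x,0,0)$. The path $(x,y,0)$ moves it into the affine space $\{y=1\}$. If $X(\Rb)=\emptyset$, then $-1$ is a sum of squares in every residue field of $X$. Hence $X$ maps Nisnevich-locally to some $U_m$, and $U_\infty$ is contractible over $X$. If $X(\Rb)\neq\emptyset$, use $\Re U_\infty=\emptyset$.
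\end{proof}

\section{Gluing up to powers of 2}\label{sec:bounded}

\subsection{A vanishing line}

For $E\in\SH(\Rb)$, let $CE$ be the cone of $\rho:(E/2)\wedge\Gm^{\wedge-1}\to E/2$.

\begin{lem}\label{lem:line}
If $E$ is very effective, then $\pi_i(CE)_n(K)=0$ whenever $n>i+\trdeg K$.
\end{lem}

\begin{proof}
The class $\mathscr C$ of spectra with this property is closed under colimits and extensions. Put $d=\trdeg K$, so that $K(\sqrt{-1})$ has cohomological dimension $\leqslant d$. Multiplication by $\rho$ on $\Hr^*_{\text{\'et}}(K,\Zb/2)$ is then surjective onto, and injective on, the degrees $>d$. By the Milnor conjecture, $\Hr\Zb\in\mathscr C$. The homotopy module $\mathbf I^{*+1}$ is in $\mathscr C$ because $2:\mathrm I^n(K)\to\mathrm I^{n+1}(K)$ is bijective for $n>d$ \cite[\S35]{EKM}. The zeroth effective Postnikov section $\widetilde\Hr$ of the sphere is an extension of these two spectra \cite[Theorem 17]{Bac17}, so $\widetilde\Hr\in\mathscr C$.

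Let $E\in\mathscr C$ and let $N$ be a bundle of rank $c$ on a smooth projective variety $V$. By Atiyah duality and the coniveau spectral sequence, $\pi_i(CE\wedge\Sigma^{-c}\mathrm{Th}(N))_n(K)$ has a finite filtration by subquotients of sums of groups $\pi_{i-e}(CE)_{n+c+e}(\kappa(v))$, where $v\in V_K$ has dimension $e$. As $\trdeg\kappa(v)=d+e$, these vanish for $n>i+d$. By resolution of singularities and purity, the objects $\Sigma^{-c}\mathrm{Th}(N)$ generate the very effective spectra. So $\mathscr C$ contains $\widetilde\Hr\wedge E$ for every very effective $E$.

Finally, the fibre $J$ of the unit of $\widetilde\Hr$ is the suspension of a very effective spectrum. The filtration of $E$ by the $m$-connective spectra $J^{\wedge m}\wedge E$ has graded pieces in $\mathscr C$, hence $E\in\mathscr C$.
\end{proof}

\begin{prop}\label{prop:high}
Let $A$ be a connective $q$-effective $S^1$-spectrum with $q\geqslant2$. Then $\pi_lR(A/2)(K)=0$ whenever $q>l+1+\trdeg K$.
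\end{prop}

\begin{proof}
By Theorem \ref{theo:eff}(b) we may assume that $A=\omega(E\wedge\Gm^{\wedge q})$ with $E$ very effective. Let $\Gamma$ be the fibre of $E\to E[\rho^{-1}]$ and put $B=\omega(\Gamma\wedge\Gm^{\wedge q})/2$. Then $R(A/2)=R(B)$ by (R1). The spectrum $B$ has an exhaustive filtration with quotients $\Sigma^{-1}\omega(CE\wedge\Gm^{\wedge n})$ for $n>q$. So it is bounded below, and $\pi_iB$ vanishes in dimension $<q-i$ by Lemma \ref{lem:line}. Lemma \ref{lem:nash} and the Postnikov filtration give $\pi_j\Re B=0$ for $j<q$. Thus $\pi_lB(K)$ and $\pi_{l+1}\tp\Re B$ both vanish.
\end{proof}

\subsection{The defect is negligible}

\begin{prop}\label{prop:negl}
If $A$ is bounded below and $2$-effective, the tower $D_n(A)$ is negligible.
\end{prop}

\begin{proof}
By Theorem \ref{theo:eff}(b) and (T2), we may assume that $A=\omega E$ with $E$ very effective. Then $u$ and $h$ act on (\ref{eq:square}). Fix $d$, $l$ and $n$; all assertions below are uniform in $K$ with $\trdeg K\leqslant d$.

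For large $q$, the group $\pi_lR(\omega(E\wedge\Gm^{\wedge q}))(K)$ is uniquely $2$-divisible by Proposition \ref{prop:high}. It is therefore unchanged when $E$ is replaced by $E[1/2]$. The summand $E^-$ contributes nothing by (R1), so $u$ kills this group. Also by (R1), $u$ is nilpotent on the cone of $\rho^q:S^0\to\Gm^{\wedge q}$. Hence $u$ is nilpotent on $\pi_lR(A)(K)$.

Next, $u$ is nilpotent on $A^{U_n}$, because $U_n(\Rb)=\emptyset$. It vanishes on $A^\Cb$, hence on $\pi_*\Be A$ by Lemma \ref{lem:weil}. It is then nilpotent on $\pi_*(\Be A)^{h_n}$, since $U_n(\Cb)$ is equivalent to a finite free $G$-complex. Altogether, some power $u^a$ kills $\pi_lD_n(A)(K)$.

On the other hand, $h$ factors through $D_n(A^\Cb)$. The tower $\Phi_n(A^\Cb)$ is null by Lemma \ref{lem:U} with $m=1$, and the tower $\Psi_n(A^\Cb)$ is null by Lemma \ref{lem:weil}. So $h$ kills the image of some transition map into $\pi_lD_n(A)(K)$. Then $2^a=u^a+h^a$ kills it too.
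\end{proof}

\section{Descent modulo 2}\label{sec:mod2}

We write $\Hr=\Hr\Zb/2$ and identify $\Hr$-modules with motives with coefficients in $\Fb_2$.

\subsection{Motivic cohomology}

\begin{lem}\label{lem:margolis}
For every $q\geqslant0$, the tower $\Phi_n(\omega(\Hr\wedge\Gm^{\wedge q}))$ is null.
\end{lem}

\begin{proof}
Write $\widetilde V$ for the cone of $V_+\to S^0$. We must consider the mod $2$ motivic cohomology groups $\widetilde\Hr^{p,q}(\widetilde U_{n,K})$. Choose $i$ with $q<2^i-1$, and $k\geqslant i+2q+2$ with $2^k\geqslant n$. Let $Q\subseteq\mathbb P^{2^k}$ be the quadric defined by the sum of squares, and let $\mathcal X$ be its \v Cech simplicial scheme. We claim that $\widetilde\Hr^{*,q}(\widetilde{\mathcal X}_K)=0$.

The Milnor operation $Q_j$ has bidegree $(2^{j+1}-1,2^j-1)$, and it is exact on $\widetilde\Hr^{*,*}(\widetilde{\mathcal X}_K)$ for $j\leqslant k$ \cite[Corollary 3.8]{Voe03}. It is therefore injective in weights $<2^j-1$. Moreover, the motive of $\mathcal X$ is the cone of a map from a shift of its $(2^k-1)$-st Tate twist to a summand of the motive of $Q$ \cite[Theorem 4.4]{Voe03}. So $\widetilde\Hr^{p,w}(\widetilde{\mathcal X}_K)=0$ for $w<2^k-1$ and $p>2w+1$. Suppose that $y\neq0$ has bidegree $(p,q)$; then $p\geqslant0$. By induction on $s\leqslant2q+2$, the class $Q_{i+s-1}\cdots Q_iy$ is nonzero and has weight $<2^{i+s}-1$. Its degree exceeds twice its weight by $p-2q+s$. For $s=2q+2$ this is a contradiction, and the claim follows.

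Mod $2$ motivic cohomology vanishes in negative degrees. So a sufficiently large skeleton $\mathcal S$ of $\mathcal X$ also has $\widetilde\Hr^{p,q}(\widetilde{\mathcal S}_K)=0$ for all $K$. There are maps $U_n\to Q\to\mathcal S$, and by Lemma \ref{lem:U} both $\mathcal S$ and $U_n$ have an essentially unique map to $U_\infty$. By compactness, some inclusion $U_n\to U_{n'}$ factors through $\mathcal S$ up to homotopy.
\end{proof}

\subsection{Spectra of Tate type}

Let $\Tsc$ be the class of effective $\Hr$-modules $M$, bounded below, such that the connectivity of $f_qM$ tends to infinity with $q$, and each slice has the form $s_qM\simeq V_q\otimes(\Hr\wedge\Gm^{\wedge q})$ for a complex $V_q$ of $\Fb_2$-vector spaces. Necessarily $V_q=\omega(s_qM\wedge\Gm^{\wedge-q})(\Rb)$. So the last condition says that a natural map between exact functors, which preserve connectivity, is an equivalence. Hence $\Tsc$ is closed under cones and shifts. It is also \emph{closed under approximation}: it contains $M$ if there are maps with arbitrarily connective cones between $M$ and objects of $\Tsc$. It contains all sums of motives $\Zb/2(b)[a]$ with $a\geqslant2b\geqslant0$.

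An $S^1$-spectrum $A$ is \emph{of Tate type} if it is bounded below and $2$-effective, and $\Hr\wedge\sigma A\in\Tsc$.

\begin{lem}\label{lem:tate}
If $M\in\Tsc$ is $2$-effective, then $\Phi_n(\omega M)$ is null and $\omega M$ is of Tate type.
\end{lem}

\begin{proof}
The spectrum $\omega M$ is $2$-effective by Theorem \ref{theo:eff}. Use the maps $M\to M/f_qM$, then the finite slice filtration, then truncations of the $V_q$. By (T2) and closure under approximation, both assertions reduce to $M=V\otimes(\Hr\wedge\Gm^{\wedge q})$ with $V$ a vector space. All functors involved preserve sums, so we may take $V=\Fb_2$. The first assertion is then Lemma \ref{lem:margolis}.

Let $K_s=\Omega^\infty\Sigma^s\omega M=\mathrm K(\Zb/2(q),q+s)$. By Freudenthal's theorem on stalks, $\Sigma^{-s}\Sigma^\infty K_s\to\omega M$ has $s$-connective cone. For $s\geqslant q$, the reduced mod $2$ motive of $K_s$ is a sum of motives $\Zb/2(b)[a]$ with $a\geqslant2b\geqslant0$, by a theorem of Voevodsky \cite[\S3]{Voe10}. So $\Hr\wedge\sigma\omega M\in\Tsc$ by approximation.
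\end{proof}

\begin{prop}\label{prop:mod2}
If $A$ is of Tate type, the tower $\Phi_n(A/2)$ is null.
\end{prop}

\begin{proof}
We may assume that $A$ is connective. Put $TB=\omega(\Hr\wedge\sigma B)$ and $\overline TB=\operatorname{fib}(B\to TB)$. By Theorem \ref{theo:eff}, the exact functor $\overline T$ preserves connective $q$-effective spectra for $q\geqslant2$. By Lemma \ref{lem:tate}, the spectra $A_m=\overline T^mA$ are of Tate type, and the towers $\Phi_n(TA_m)$ are null. Hence so is $\Phi_n(A/A_m)$ for each $m$.

It suffices to show that the tower $(A_m/2)_m$ is null. Indeed, $U_n$ has finite cohomological dimension, so $(\Phi_n(A_m/2))_m$ is then null for each $n$. Thus $\pi_l\Phi_n(A/2)$ injects into $\pi_l\Phi_n((A/A_m)/2)$ in dimension $\leqslant d$ for large $m$, and (T2) applies. We treat $\tp\Re(A_m/2)$ and $R(A_m/2)$ separately.

The map $A_m\to TA_m$ is split injective after applying $\Hr\wedge\sigma$. The real realisation of $\Hr$ is an $\Hr\Fb_2$-module, and it is nonzero because $\rho$ is not nilpotent in $\mathrm K^{\mathrm M}_*(\Rb)/2$. Therefore $\Re A_{m+1}\to\Re A_m$ is zero on mod $2$ homology. These spectra are connective, and the Postnikov sections of the mod $2$ Moore spectrum are finite extensions of shifts of $\Hr\Fb_2$. So each tower $\pi_l\Re(A_m/2)$ is pro-zero, and $\tp\Re(A_m/2)$ is null by (R2).

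For $R(A_m/2)$, Theorem \ref{theo:eff}(b) and (T2) allow us to replace $A$ by $\omega E$, with $E$ connective and $2$-effective. Fix $d$ and $l$. For $q>\max(1,l+1+d)$, Proposition \ref{prop:high} shows that $\pi_lR(\overline T^m\omega f_qE/2)$ vanishes in dimension $\leqslant d$ for all $m$. We are left with finitely many spectra $B=\omega(s_jE/2)$. Slices are $\Hr\Zb$-modules \cite{Lev08}, so $B$ is a retract of $\omega N$ for an $\Hr$-module $N$. For any such retract, $B\to TB$ is split injective. So $\overline TB\to B$ is zero, and $\overline TB$ is again such a retract, namely of $\Sigma^{-1}TB$. All transition maps of $(\overline T^mB)_m$ therefore vanish, which completes the proof.
\end{proof}

\section{Vector bundles}\label{sec:bundles}

\subsection{From spectra to spaces}

Call a pointed motivic space $Y$ \emph{admissible} if it is simply connected, $\Sigma^\infty Y$ is of Tate type, the homotopy groups of $\Re Y$ and $\Be Y$ are finitely generated, and
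\begin{equation}\label{eq:sullivan}
(\Re Y)^\wedge_2\longrightarrow\bigl((\Be Y)^\wedge_2\bigr)^{hG}
\end{equation}
is an equivalence. The space $\Be Y$ is then $3$-connected, by Theorem \ref{theo:eff}(a).

\begin{lem}\label{lem:adm}
The space $\BSL_r$ is admissible.
\end{lem}

\begin{proof}
It is simply connected because $\mathrm{SL}_r$ is $\Ab^1$-connected. The cofibre of $\BSL_{j-1}\to\BSL_j$ is the Thom space of a bundle of rank $j$, so $\Sigma^\infty\BSL_r$ is $2$-effective. Its motive is a sum of motives $\Zb(b)[2b]$. Its realisations are $\BSO(r)$ and $\BSU(r)$.

For a compact Lie group $\Gamma$ whose group of components is a $2$-group, $\Map(\mathrm BG,\mathrm B\Gamma^\wedge_2)$ is the disjoint union, over conjugacy classes of homomorphisms $G\to\Gamma$, of the $2$-completed classifying spaces of their centralisers (\cite{DZ}; see also \cite[\S3]{JMO}). Take $\Gamma=\mathrm{SU}(r)\rtimes G$. Every symmetric matrix in $\mathrm{SU}(r)$ has the form $gg^T$ with $g\in\mathrm{SU}(r)$. So the sections of $\Gamma\to G$ form one conjugacy class, with centraliser $\mathrm{SO}(r)\times G$. Passing to the fibre over the identity of $\mathrm BG$ gives (\ref{eq:sullivan}).
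\end{proof}

\begin{lem}\label{lem:tower}
If $Y$ is admissible, there is a tower of motivic spaces under $Y$ with $Y_0=*$ and fibre sequences
\[Y_k\to Y_{k-1}\to\Omega^\infty\Sigma L_k,\]
where $L_k$ is $(k+1)$-connective and of Tate type, and the connectivity of $Y\to Y_k$ tends to infinity.
\end{lem}

\begin{proof}
Apply the Goodwillie tower of the identity sectionwise to $Y$. It is a tower of principal fibrations, it commutes with stalks, and it converges with increasing connectivity on simply connected spaces \cite{Goo}. Now apply motivic localisation. This preserves connectivity and fibre sequences with simply connected base \cite[Theorem 2.3.3]{AWW}, and so commutes with $\Omega^\infty$ on the layers. We obtain
\[L_k=\bigl(\partial_k\wedge(\Sigma^\infty Y)^{\wedge k}\bigr)_{h\Sigma_k},\]
where $\partial_k$ is a finite wedge of spheres $S^{1-k}$ \cite{Joh}. This spectrum is $(k+1)$-connective and $2$-effective. The skeleta of $\mathrm B\Sigma_k$ approximate its motive by finite extensions of shifts of the $k$-th tensor power of the motive of $Y$. The slice filtration shows that $\Tsc$ is closed under tensor products, so $L_k$ is of Tate type.
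\end{proof}

For a simply connected pointed $G$-space $B$ and $l\geqslant1$, or a bounded below $G$-spectrum and any $l$, obstruction theory gives a pro-isomorphism
\begin{equation}\label{eq:pro}
(\pi_lB^{h_n})_n\cong\bigl(\pi_l(\tau_{\leqslant m}B)^{hG}\bigr)_m.
\end{equation}
Each group on the right has a finite filtration by subquotients of the groups $\Hr^s(G,\pi_{l+s}B)$.

\begin{lem}\label{lem:top}
Let $Y$ be admissible. The tower $\pi_l\Psi_n(Y)$ is pro-trivial for $l\leqslant1$, and $2$ acts on it as a pro-isomorphism for $l\geqslant2$. If $Y=\BSL_r$ with $r$ odd, it is pro-trivial for all $l$.
\end{lem}

\begin{proof}
Let $B=\Be Y$ and let $\Pi_{l,m}$ be the right side of (\ref{eq:pro}). As $B$ is $3$-connected, $\Pi_{1,m}$ and $\Pi_{2,m}$ are finite $2$-groups, and completing $B$ does not change them. For $l\geqslant2$ the group $\Pi_{l,m}$ is finitely generated, and completing $B$ tensors it with $\Zb_2$. Inverse limits of compact groups are exact. So (\ref{eq:sullivan}) gives $\lim_m\Pi_{1,m}=1$, and $\lim_m\Pi_{l,m}\otimes\Zb_2=\pi_l(\Re Y)\otimes\Zb_2$ for $l\geqslant2$.

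A tower of finite groups with trivial limit is pro-trivial. This settles $\pi_0\Psi_n=\pi_1B^{h_n}$. For $l\geqslant2$, let $C_m$ be the kernel or the cokernel of $\pi_l\Re Y\to\Pi_{l,m}$. Then $\lim C_m\otimes\Zb_2=0$, so the towers of finite groups $C_m/2$ and $C_m[2]$ are pro-zero. Thus $2$ is a pro-isomorphism of $(C_m)$, and hence of $\pi_l\Psi_n$ for $l\geqslant1$. The tower $\pi_1\Psi_n$ is a quotient of $(\Pi_{2,m})$, so it is pro-zero.

For odd $r$, the map $\pi_*\BSO(r)\to(\pi_*\BSU(r))^G$ is bijective after inverting $2$, by Harris's splitting \cite{Har}. All the $C_m$ are then finite $2$-groups, and (T1) applies.
\end{proof}

\begin{theo}\label{theo:spaces}
If $Y$ is admissible, the towers $D_n(Y)$, $\pi_0P_n(Y)$ and $\pi_0(Y^{U_n})$ are null. If $Y=\BSL_r$ with $r$ odd, so is $\Phi_n(Y)$.
\end{theo}

\begin{proof}
Let $L$ be $2$-connective and of Tate type. Propositions \ref{prop:mod2} and \ref{prop:negl} give, for every $l$:
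\begin{itemize}
\item[(a)] $2$ is a pro-isomorphism of $\pi_l\Phi_n(L)$;
\item[(b)] $\pi_l\Phi_n(L)\to\tp\pi_l\Psi_n(L)$ has negligible kernel and cokernel.
\end{itemize}
For $l\leqslant1$, the group $\pi_l\Psi_n(L)$ is a quotient of $\pi_{l+1}(\Be L)^{h_n}$. As $\Be L$ is $4$-connective, this tower is negligible by (\ref{eq:pro}). By (a), (b) and (T1), the tower $\pi_l\Phi_n(L)$ is null for $l\leqslant1$. In particular $\pi_0(L^{U_n})$ is null.

All corners of (\ref{eq:square}) preserve the fibre sequences of Lemma \ref{lem:tower}. By induction on $k$, the towers $\pi_0(Y_k^{U_n})$, $\pi_0\Phi_n(Y_k)$ and $\pi_1\Phi_n(Y_k)$ are null. For $l\geqslant2$ we have exact sequences of abelian sheaves
\[\pi_{l+1}\Phi_n(Y_{k-1})\to\pi_l\Phi_n(L_k)\to\pi_l\Phi_n(Y_k)\to\pi_l\Phi_n(Y_{k-1})\to\pi_{l-1}\Phi_n(L_k),\]
and likewise for $\Psi_n$. The five lemma, modulo null or negligible towers, gives (a) and (b) for $Y_k$ and $l\geqslant2$. For fixed $d$, $l$ and $n$, the sheaves in question agree for $Y$ and $Y_k$ in dimension $\leqslant d$ when $k$ is large. By (T2), applied to the relevant kernels and cokernels, all these statements hold for $Y$.

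Now consider $\pi_l\Phi_n(Y)\to\tp\pi_l\Psi_n(Y)$ and use Lemma \ref{lem:top}. For $l\leqslant1$ both sides are null. For $l\geqslant2$, multiplication by $2$ is a pro-isomorphism of both sides, hence of the kernel and the cokernel. These are negligible, so they are null by (T1). It follows that $D_n(Y)$ is null, and that $\Phi_n(\BSL_r)$ is null for odd $r$. The fibre sequence $\tp\Psi_n(Y)\to P_n(Y)\to Y^{U_n}$ shows that $\pi_0P_n(Y)$ is null.
\end{proof}

\subsection{Question (A)}

\begin{lem}\label{lem:section}
Let $F^0\to\dots\to F^{d+1}$ be sheaves of spaces on the small Nisnevich site of a variety of dimension $\leqslant d$. Suppose that $F^0$ has nonempty stalks, and that each map $S^l\to F^l$ on a stalk becomes null-homotopic in $F^{l+1}$. Then $F^{d+1}$ has a global section.
\end{lem}

\begin{proof}
We construct $(l-1)$-connected sheaves $C^l$ over $F^l$, starting with $C^0=F^0$. To obtain $C^{l+1}$, attach a cell for each map $W\times S^l\to C^l$, with $W$ \'etale, and each extension of it to a map $W\times D^{l+1}\to F^{l+1}$. The stalks of $C^{l+1}$ are $l$-connected by hypothesis. The site has homotopy dimension $\leqslant d$, so $C^{d+1}$ has a section.
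\end{proof}

\begin{theo}\label{theo:main}
Given $d$, $r$ and $n$, there is $n'\geqslant n$ such that assertions (i) and (ii) of the introduction hold for every smooth real affine variety $X$ of dimension $\leqslant d$. If $r$ is odd, $n'$ can be chosen so that moreover $\Vsc_r(X)\to\Vsc_r(X\times U_{n'})$ is injective, and these two sets have the same image in $\Vsc_r(X\times U_n)$.
\end{theo}

\begin{proof}
We may assume that $n\geqslant4$. Over any field, $U_n$ is then the complement of a smooth hyperplane section in a smooth quadric of dimension $\geqslant3$. So $X$ and $X\times U_n$ have the same units and Picard group. Also $\mathrm{BO}(1)\to\mathrm{BU}(1)^{h_n}$ is an equivalence, because the homotopy groups of the target are $\Hr^{2-l}(G,\Zb(1))$. Thus both rows of (\ref{eq:square}) are equivalences for the connected sheaf $\mathrm B\Gm$. By the fibre sequence $\BSL_r\to\BGL_r\to\mathrm B\Gm$, the conclusions of Theorem \ref{theo:spaces} hold for $Y=\BGL_r$ as well.

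Let $y\in P_{n'}(Y)(X)$. For $m\leqslant n'$, let $F_m$ be the sheaf on $X$ of lifts to $Y$ of the image of $y$ in $P_m(Y)$. Since $\pi_0P_m(Y)$ is null, the tower $(F_m)$ is locally equivalent to $(D_m(Y))$ up to any prescribed level, once $n'$ is large enough. Since $D_m(Y)$ is null, we can select levels to which Lemma \ref{lem:section} applies. Thus $F_n$ has a section. All choices depend only on $d$, $r$ and $n$.

Given two sections of $F_{n'}$, the sheaves of paths between their images in the $F_m$ are likewise locally equivalent to $\Omega D_m(Y)$ up to any prescribed level. So, after increasing $n'$, the two sections become homotopic in $F_n$. In particular $\pi_0Y(X)\to\pi_0P_{n'}(Y)(X)$ is injective.

For smooth affine $W$ we have $\pi_0Y(W)=\Vsc_r(W)$ \cite{AHW}. Moreover $\Re Y=\mathrm{BO}(r)$, and maps $X(\Rb)\to\mathrm{BU}(r)^{h_{n'}}$ classify Real bundles on $X(\Rb)\times U_{n'}(\Cb)$. The data in (i) therefore give a path in $P_{n'}(Y)(X)$, and the data in (ii) give a point of it. This proves both assertions. For odd $r$, repeat the argument with $Y^{U_m}$ and $\Phi_m(Y)$ in place of $P_m(Y)$ and $D_m(Y)$.
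\end{proof}

\begin{cor}\label{cor:odd}
Given $d$ and odd integers $r\leqslant r'$, there is $n$ such that, for every smooth real affine variety $X$ of dimension $\leqslant d$:
\begin{itemize}
\item[(a)] a tuple of cycles lies in the image of $\varphi_r(X)$ if, and only if, its pullback lies in that of $\varphi_r(X\times U_n)$;
\item[(b)] a bundle of rank $r'$ on $X$ has a free summand of rank $r'-r$ if, and only if, it has one on $X\times U_n$.
\end{itemize}
\end{cor}

\begin{proof}
Let $A=\omega(\Hr\Zb\wedge\Gm^{\wedge i})$. On $A$ we have $2=h$, which factors through $A^\Cb$, so $\Phi_n(A)$ is negligible. By Lemma \ref{lem:margolis} and (T1) it is null. Hence, for some $m$ independent of $X$, the maps $\CH^i(X)\to\CH^i(X\times U_m)$ are injective for $i\leqslant r$. By the theorem we may assume the same for $\Vsc_{r'}$. Now choose $n$ so that every rank $r$ bundle on $X\times U_n$ restricts on $X\times U_m$ to a pullback from $X$.
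\end{proof}

\begin{exe}\label{exe:sharp}
One cannot take $n=1$ in odd rank. For odd $r\neq1,3,7$, the tangent bundle of the real algebraic $r$-sphere is nontrivial. It is trivial over $\Cb$, because the shorter row $(x_0+\sqrt{-1}\,x_1,x_2,\dots,x_r)$ is unimodular.

For even $r$, no $n$ suffices without the real locus. Let $X\simeq\Ab^{r+1}\setminus0$ be the quadric $\sum_{i=0}^rx_iy_i=1$. Let $E_a$ be the pullback of its universal stably free bundle along the motivic self-map of degree $u^a$ \cite{Mor}. The Euler number of $E_a(\Rb)$ on $X(\Rb)\simeq S^r$ is $\pm2^{a+1}$, so $E_a$ is nontrivial. But $u^a=2^{a-1}u$ vanishes in $\mathrm{GW}(\Rb(U_n))$ for large $a$. It then kills all homotopy sheaves of the double loop space $\underline{\Map}_*(X,\BGL_r)$ over $U_n$. As $U_n$ has finite cohomological dimension, $E_a$ is trivial on $X\times U_n$ for $a$ larger still.
\end{exe}

\subsection{Question (B)}

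For a subring $\Lambda\subseteq\Qb$, the $\Lambda$-localisation of a simply connected motivic space tensors its homotopy sheaves with $\Lambda$ \cite[\S4]{AFH}.

\begin{theo}\label{theo:odd}
Suppose that $1/2\in\Lambda$ and let $Y=(\BSL_r)_\Lambda$. Then
\[Y\longrightarrow(Y^\Cb)^{hG}\times_{\tp(\BSU(r)_\Lambda^{hG})}\tp\,\BSO(r)_\Lambda\]
is an equivalence.
\end{theo}

\begin{proof}
Localising the tower of Lemma \ref{lem:tower} gives a tower for $Y$ with layers $L_k\otimes\Lambda$. It shows that the realisations of $Y$ are $\BSO(r)_\Lambda$ and $\BSU(r)_\Lambda$. All the functors in the statement preserve its fibre sequences and its limit. By Lemma \ref{lem:weil}, it thus suffices to prove that $R(A)\to R(A^\Cb)^{hG}$ is an equivalence when $A$ is connective and $2$-effective, with $2$ invertible.

Homotopy fixed points preserve the connectivity of such spectra. By Theorem \ref{theo:eff}(b) we may therefore assume that $A=\omega E^+$ or $A=\omega E^-$. In the second case $R(A)=0$ by (R1), and $A^\Cb=0$. In the first case $h$ is invertible, so $A$ is a retract of $B=A^\Cb$. The map $B\to(B^\Cb)^{hG}$ is an equivalence because $B^\Cb$ is coinduced from $B$. So is $\Re B\to(\Be B)^{hG}$, by Lemma \ref{lem:weil}.
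\end{proof}

For even $r$, let $\gamma:\Hr^*(X,\Qb(r))\to\Hr^*(X(\Rb),\Qb)$ be the Betti cycle class map on motivic cohomology, followed by restriction from $X(\Cb)$ to $X(\Rb)$.

\begin{cor}\label{cor:rational}
Let $X$ be a smooth real variety and put $V=[X,(\BSL_r)_\Qb]$. If $r$ is odd, Chern classes give a bijection $V\cong\prod_{i=2}^r\CH^i(X)_\Qb$. If $r$ is even, Chern classes and the topological Euler class map $V$ onto
\[\Bigl\{(c,e)\in\prod_{i=2}^r\CH^i(X)_\Qb\times\Hr^r(X(\Rb),\Qb)\ :\ \gamma(c_r)=(-1)^{r/2}e^2\Bigr\},\]
and the fibre over $(c,e)$ is a torsor under
\[\Hr^{2r-1}(X(\Rb),\Qb)\big/\bigl(e\cup\Hr^{r-1}(X(\Rb),\Qb)+\gamma\,\Hr^{2r-1}(X,\Qb(r))\bigr).\]
\end{cor}

\begin{proof}
Let $Y=(\BSL_r)_\Qb$ and $Z=\prod_{i=2}^r\mathrm K(\Qb(i),2i)$. Over $\Cb$, the fundamental class $\Ab^i\setminus0\to\mathrm K(\Zb(i),2i-1)$ is a rational equivalence \cite[\S5]{AFH}. By induction on $r$, the Chern classes $Y\to Z$ are an equivalence over $\Cb$. Rational motivic cohomology satisfies Galois descent, so $(Y^\Cb)^{hG}\simeq Z$.

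The map $\BSO(r)_\Qb\to\BSU(r)_\Qb^{hG}=\prod_{2\leqslant2j\leqslant r}\mathrm K(\Qb,4j)$ is given by the signed Pontryagin classes. It is an equivalence for odd $r$. For even $r$ it is a base change of the map $(-1)^{r/2}e^2:\mathrm K(\Qb,r)\to\mathrm K(\Qb,2r)$. In the latter case, Theorem \ref{theo:odd} identifies $\Map(X,Y)$ with the fibre of
\[\gamma(c_r)-(-1)^{r/2}e^2:\Map(X,Z)\times\Map(X(\Rb),\mathrm K(\Qb,r))\to\Map(X(\Rb),\mathrm K(\Qb,2r)).\]
On $\pi_1$ at $(c,e)$, this map sends $((a_i)_i,v)$ to $\gamma(a_r)\pm2e\cup v$. The homotopy exact sequence gives the result.
\end{proof}

\end{document}
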